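\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{introth}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{intrormk}[introth]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[Cremona groups over finite fields]{The relative hyperbolicity of plane Cremona groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a geometrically rational surface over a finite field, for instance the projective plane. Modulo birational transformations, $S$ has only finitely many pencils of genus zero or one, and the group $\Bir(S)$ is hyperbolic relative to their stabilizers. As a consequence, the group of birational transformations of every surface over $\overline{\FF}_p$ satisfies the Farrell--Jones conjecture.
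\end{abstract}

\maketitle

The plane Cremona group $\Bir(\PP^2_k)$ acts by isometries on a hyperbolic space of infinite dimension (Manin \cite{Ma}, Cantat \cite{Ca}). Cantat--Lamy \cite{CL} used this action to construct normal subgroups when $k$ is algebraically closed. Shepherd-Barron \cite{SB} did so for finite $k$, after observing that the action is then properly discontinuous. Over every field the group is acylindrically hyperbolic, by Lonjou \cite{Lo16} and Dahmani--Guirardel--Osin \cite{DGO}. These results concern the neighborhood of the axis of a loxodromic element, and they leave open whether the group as a whole is negatively curved away from some explicit subgroups. Here we show that this is the case over a finite field. The Cremona group then behaves like a geometrically finite Kleinian group, whose cusps are the pencils of curves of genus zero and one.

Unless stated otherwise, $k$ is a finite field of any characteristic. Surfaces are smooth, projective and geometrically integral, and all maps are defined over $k$. A \emph{pencil} on a geometrically rational surface $S$ is a morphism $\varphi\colon Y\to\PP^1$ with $\varphi_*\cO_Y=\cO_{\PP^1}$ from a birational model $Y$ of $S$. We identify two pencils which define the same subfield of $k(S)$. The \emph{genus} of a pencil is the arithmetic genus of its generic fiber.

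\begin{introth}\label{A}{\rm (= Theorems \ref{pencils} and \ref{main})}
Let $S$ be a geometrically rational surface over a finite field.
\begin{enumerate}
\item The pencils of genus zero or one on $S$ form finitely many orbits under $\Bir(S)$.
\item Choose one pencil from each orbit, and let $P_1,\dots,P_m$ be those of their stabilizers which are infinite. Then $\Bir(S)$ is hyperbolic relative to $P_1,\dots,P_m$. More precisely, it has a cusp uniform action on a proper $\mathrm{CAT}(-1)$ space, whose maximal parabolic subgroups are the conjugates of the $P_i$.
\end{enumerate}
\end{introth}

Relative hyperbolicity is meant in the strong sense, for countable groups which need not be finitely generated. We recall Gromov's definition in Section \ref{proofs}. By Hruska \cite{Hr} it is equivalent to those of Bowditch and Osin. Thus $\Bir(\PP^2_k)$ has a finite presentation relative to the $P_i$, with linear relative Dehn function.

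Each $P_i$ is virtually a linear group over $k(t)$. Therefore the theorems of Bartels \cite{Ba} and R\"uping \cite{Ru} become applicable.

\begin{introth}\label{B}{\rm (= Theorem \ref{FJ})}
Let $S$ be any surface over an algebraic extension of $\FF_p$. Then $\Bir(S)$ and all its subgroups satisfy the $K$- and $L$-theoretic Farrell--Jones conjecture with coefficients in additive categories.
\end{introth}

For example, the Whitehead group $\mathrm{Wh}(\Gamma)$ and the reduced class group $\widetilde K_0(\ZZ\Gamma)$ vanish for every torsion-free subgroup $\Gamma$ of the plane Cremona group over $\overline{\FF}_p$. The proof of Theorem \ref{A} also gives a finiteness property of the dynamical degree $\delta(g)$.

\begin{introth}\label{C}{\rm (= Theorem \ref{conj})}
Let $S$ be as in Theorem \ref{A} and let $c$ be a real number. The elements $g\in\Bir(S)$ with $1<\delta(g)\leq c$ form finitely many conjugacy classes.
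\end{introth}

This should be compared with Blanc--Cantat \cite{BC}, who bound the degree of a suitable conjugate of $g$ in terms of $\delta(g)$ when $S=\PP^2$ and the field is algebraically closed.

The proof of Theorem \ref{A} takes place in the closed convex set $\cC$ spanned by the nef classes $x$ with $(x^2)=1$ and $(K,x)\leq 0$, on all models of $S$. For the plane over an algebraically closed field, essentially this set was introduced by Lonjou \cite{Lo19a}. She studied its Voronoi tessellation, including the cells at infinity, and derived from it a hyperbolic graph which is not locally finite \cite{Lo19b}. Our first point is that over a finite field $\cC$ is \emph{locally compact}, although the ambient space is not (Section \ref{nef}).

The second point is a reduction theory for $\cC$ (Section \ref{pen}). We simplify a class $x$ by the minimal model program with scaling, as in the Noether--Fano method \cite{Co,Is}. The equation $(x^2)=1$ then becomes a sum of non-negative terms, see \eqref{key}. From this we read off that $x$ is equivalent to a class of bounded degree, unless it lies deep in a horoball centered at a pencil of genus zero or one. The theorems are deduced in Section \ref{proofs}. For automorphism groups of $K3$ surfaces, where the dimension is finite, an analogous geometrical finiteness was obtained from the cone conjecture by Kikuta \cite{Ki}.

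\begin{intrormk}
For $S=\PP^2$ the pencils in Theorem \ref{A} are classical. By the classification of rational conic bundles (see \cite{Is,Sch}), a pencil of genus zero is equivalent to that of the lines through a rational point, of the conics through a point of degree four, or of the conics through two points of degree two. The stabilizer of the first one is the de Jonqui\`eres group $\PGL_2(k(t))\rtimes\PGL_2(k)$. The pencils of genus one are forms of Halphen pencils. We shall not use these descriptions.
\end{intrormk}

\begin{intrormk}
Theorem \ref{A} is false for the plane over every infinite field. Indeed, the diagonal torus is then infinite and preserves two pencils of lines, whereas two distinct maximal parabolic subgroups have finite intersection. Our method does not decide the Farrell--Jones conjecture for $\Bir(\PP^2_{\mathbb C})$.
\end{intrormk}

\section{Nef classes}\label{nef}

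We use Mori's theorem for a surface $Y$ over $k$ in the following form (\cite[Chapter 2]{Mo}, \cite[III.2]{Ko}). If $K_Y$ is not nef, then the closed cone of curves has a $K_Y$-negative extremal ray. Every such ray can be contracted, and one of the following holds.
\begin{enumerate}
\item[(a)] The contraction is the blow-up of a closed point of a surface.
\item[(b)] The Picard number is two and the contraction is a conic bundle over a smooth curve.
\item[(c)] The Picard number is one and $-K_Y$ is ample.
\end{enumerate}
In case (c), $Y$ is geometrically rational. In case (b), it is so exactly when the base has genus zero, and then the base is $\PP^1$ because $k$ is finite.

Let $S$ be a geometrically rational surface and put $G=\Bir(S)$. A \emph{model} is a surface $Y$ together with a birational map to $S$. The group $G$ acts on the models by composition, and any isomorphism between the underlying surfaces of two models is induced by an element of $G$. We put
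\[L=\varinjlim \Pic(Y),\qquad V=L\otimes\R,\]
where the limit is taken over all models with respect to pull-back. The intersection form, the notion of a nef class, and the \emph{anticanonical degree}
\[\kappa(x)=-(K_Y,x)\qquad (x\in\Pic(Y)\otimes\R)\]
are compatible with pull-back. Hence they are defined on $V$ and are invariant under $G$.

We may replace $S$ by a model of type (b) or (c). Then $S$ has a very ample class $h$ with $\kappa(h)>0$. In case (c) we take a multiple of $-K_S$, and in case (b) we add many fibers to a very ample class. We fix such an $h$ and put $o=h/\sqrt{(h^2)}$.

By the Hodge index theorem, $\|x\|^2=2(x,o)^2-(x^2)$ is a positive definite form on $V$. Let $\overline V$ be the completion. The space
\[\HH=\{x\in\overline V\mid (x^2)=1,\ (x,o)>0\},\qquad \cosh d(x,x')=(x,x'),\]
is a real hyperbolic space of infinite dimension, on which $G$ acts by isometries (cf.\ \cite{Ca,CL}). It is a complete $\mathrm{CAT}(-1)$ space, its topology is that of the norm, and its geodesics are cut out by linear planes. Points at infinity are represented by isotropic vectors $\xi$ with $(\xi,o)>0$, and $\log (x,\xi)$ is a Busemann function. For such vectors $\xi,\xi'$ and for $x,x'\in\HH$, we have the elementary inequalities
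\begin{equation}\label{horo}
(x',\xi)\leq e^{d(x,x')}(x,\xi),\qquad (\xi,\xi')\leq 2(x,\xi)(x,\xi').
\end{equation}

We first record two consequences of the finiteness of $k$. For the plane, the first one is \cite[Proposition 5.15]{SB}.

\begin{lem}\label{finite}
Let $c$ be a real number.
\begin{enumerate}
\item Only finitely many $g\in G$ satisfy $(h,gh)\leq c$.
\item Consider the pairs $(Y,A)$ of a model and an ample class $A\in\Pic(Y)$ such that $(A^2)$, $|(K_Y,A)|$ and $|(K_Y^2)|$ are at most $c$. They form finitely many $G$-orbits.
\end{enumerate}
\end{lem}
\begin{proof}
A geometrically integral subvariety of degree $e$ in $\PP^n_k$ is the zero set of the forms of degree $e$ which vanish on it. Hence there are only finitely many such subvarieties for given $n$ and $e$. The graph of $g$ has degree $2(h^2)+2(h,gh)$ in the Segre embedding of $S\times S$, and (1) follows.

In (2) only finitely many Hilbert polynomials occur. By the theorem of Matsusaka--Mumford \cite{MM} on smooth polarized surfaces, which holds in every characteristic, there is an integer $n$ depending only on the Hilbert polynomial such that $nA$ is very ample. It embeds $Y$ as a non-degenerate surface of bounded degree, hence in a projective space of bounded dimension. As $\Pic(Y)$ is torsion-free, the embedded surface determines $A$. Thus the pairs fall into finitely many isomorphism classes, that is, into finitely many $G$-orbits.
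\end{proof}

The proof of (1) does not use rationality. In particular, for any surface over $k$, the automorphism group acts on the numerical classes of divisors with finite kernel.

Let $\mathcal B$ be the set of closed points of $S$, infinitely near ones included. For $p\in\mathcal B$ we denote by $d_p$ its degree over $k$ and by $e_p\in L$ the class of its exceptional curve. The \emph{height} $n_p$ is the number of points $q\in\mathcal B$ such that $p$ is equal or infinitely near to $q$. Since every birational morphism of surfaces is a composite of blow-ups of closed points, we have the orthogonal decomposition
\[V=(\Pic(S)\otimes\R)\oplus\bigoplus_{p\in\mathcal B}\R e_p,\qquad (e_p^2)=-d_p,\quad \kappa(e_p)=d_p.\]

\begin{prop}\label{compact}
For every $c$, the set
\[N_c=\{x\in V\mid x\text{ is nef},\ \kappa(x)\geq0,\ (x,h)\leq c\}\]
is relatively compact in $\overline V$. It contains only finitely many elements of $L$.
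\end{prop}
\begin{proof}
Write $x\in N_c$ as $x=y-\sum a_pe_p$ with $y\in\Pic(S)\otimes\R$. We have $\|y\|^2\leq\|x\|^2\leq 2(x,o)^2$. Hence $N_c$ is bounded and $\kappa(y)\leq c'$ for a constant $c'$. The condition $\kappa(x)\geq 0$ gives
\[\sum_p d_pa_p\leq c'.\]
Since $x$ is nef, $d_pa_p=(x,e_p)\geq0$. If $p$ is infinitely near to $q$, then $e_q-e_p$ is effective, so that $d_qa_q\geq d_pa_p$. Therefore $n_pd_pa_p\leq c'$ for all $p$.

For $n\geq 1$, let $\mathcal B_n$ be the set of $p$ with $n_pd_p\leq n$. A surface over $k$ has finitely many closed points of degree at most $n$, and so $\mathcal B_n$ is finite by induction on the height. Outside $\mathcal B_n$ we have $a_p\leq c'/n$, whence
\[\Bigl\|\sum_{p\notin\mathcal B_n}a_pe_p\Bigr\|^2=\sum_{p\notin\mathcal B_n}d_pa_p^2\leq \frac{c'^2}{n}.\]
Thus $N_c$ lies within distance $c'/\sqrt n$ of a bounded subset of a finite dimensional space. As $n$ is arbitrary, $N_c$ is totally bounded. The last assertion follows because $(h^2)\|x\|^2$ is a positive integer for every nonzero $x\in L$.
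\end{proof}

We define $\cC\subset\HH$ to be the closure of the set
\[\{x\in V\cap\HH\mid x\text{ is nef},\ \kappa(x)\geq0\}.\]
It is convex and $G$-invariant, and it contains $o$. Proposition \ref{compact} and Lemma \ref{finite} (1) give the following.

\begin{cor}\label{proper}
The set $\cC$ is a proper $\mathrm{CAT}(-1)$ space, and the action of $G$ on it is properly discontinuous.
\end{cor}

\section{Pencils of genus zero and one}\label{pen}

The \emph{class} of a pencil is the primitive element of $L$ on the ray spanned by its fibers. We denote by $\Xi$ the set of classes of pencils of genus zero or one. Each $\xi\in\Xi$ is nef and isotropic, and $\kappa(\xi)\geq0$ by the adjunction formula. The fibers of a pencil are not contracted by a different pencil. Hence a pencil is determined by its class, and
\begin{equation}\label{meet}
(\xi,\xi')\geq1\qquad\text{for distinct }\xi,\xi'\in\Xi.
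\end{equation}
In particular the stabilizer $G_\xi$ of $\xi$ is at the same time that of the pencil and that of the ray $\R_+\xi$. The next two lemmas are well known, and we include their short proofs.

\begin{lem}\label{stab}
For $\xi\in\Xi$, a subgroup of finite index of $G_\xi$ embeds in $\GL_n(k(t))$ for some $n$. If the genus is one, then $G_\xi$ is finitely generated and virtually abelian.
\end{lem}
\begin{proof}
In genus zero, $G_\xi$ acts on the base through the finite group $\PGL_2(k)$. The kernel is the automorphism group of a conic over $k(t)$, which lies in $\PGL_3(k(t))\subset\GL_9(k(t))$.

In genus one, the relatively minimal model $Y$ of the pencil is unique \cite[Section 9.3]{Liu}, so that $G_\xi\subset\Aut(Y)$. This group acts on the hyperbolic lattice $\Pic(Y)$ with finite kernel, and it fixes an isotropic vector. The stabilizer of such a vector in the orthogonal group of the lattice is virtually free abelian of finite rank. Hence so is $G_\xi$. Finally, $\ZZ^n$ is a group of diagonal matrices over $k(t)$.
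\end{proof}

\begin{lem}\label{halphen}
Let $W$ be a model such that $-K_W$ is nef and $(K_W^2)=0$. Then $-K_W$ is a positive integral multiple of an element of $\Xi$.
\end{lem}
\begin{proof}
For $j\geq0$, the Riemann--Roch theorem gives
\[h^0(-jK_W)-h^1(-jK_W)=1.\]
Take $D\in|-K_W|$, which is not zero. Suppose that $h^0(jD)=1$ for all $j\geq 0$. Then $h^1(jD)=0$ for all $j\geq0$, and the restriction sequence shows that $h^0(\cO_D(jD))=0$ for all $j\geq1$. On the other hand, $\cO_D(D)$ has degree zero on every geometric component of $D$. It thus lies in the finite group $\Pic^0_{D/k}(k)$, and some power of it is trivial. This is a contradiction.

Hence some $|jD|$ has a nonzero moving part $M$. Since $D$ is nef and isotropic, we have $(D,M)=0$. By the Hodge index theorem $M$ is proportional to $D$ and $(M^2)=0$, so $|M|$ has no base points. The Stein factorization of the associated morphism is a pencil. Its fibers are proportional to $-K_W$, and their genus is one.
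\end{proof}

We now bring an ample class into a normal form.

\begin{lem}\label{scaling}
Let $x$ be a real ample class on a model $Y$. There are blow-ups of closed points
\[Y=Y_n\to Y_{n-1}\to\dots\to Y_0=Z\]
and real numbers $\lambda>0$, $\mu\geq 0$ and $\lambda\geq a_1\geq\dots\geq a_n>0$ such that
\begin{equation}\label{form}
x=-\lambda K_Z+\mu f-\sum_{i=1}^n a_ie_i .
\end{equation}
Here $e_i$ is the exceptional class of $Y_i\to Y_{i-1}$. Either $Z$ is of type {\rm (b)} and $f$ is the fiber over a rational point, or $Z$ is of type {\rm (c)} and $f=0$, $\mu=0$. The push-forward of $x$ to each $Y_i$ is ample.
\end{lem}
\begin{proof}
Let $s>0$ be the largest number for which $x+sK_Y$ is nef. This class is not ample, so it vanishes on an extremal ray of the closed cone of curves. The ray is $K_Y$-negative because $x$ is ample. We contract it.

In case (c) we have $x+sK_Y=0$. In case (b), $x+sK_Y$ is a nef class orthogonal to $f$, hence equal to $\mu f$ with $\mu\geq 0$. In both cases we stop and put $\lambda=s$.

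In case (a), let $\pi\colon Y\to Y'$ be the contraction and $e$ its exceptional class. The class $x'=\pi_*x$ is ample by Nakai's criterion. From $(x+sK_Y,e)=0$ we get $x=x'-se$ and $x+sK_Y=\pi^*(x'+sK_{Y'})$. Thus $x'+sK_{Y'}$ is nef, and the number $s$ attached to $x'$ is not smaller than that attached to $x$. We conclude by induction on the Picard number.
\end{proof}

Let $d_i=-(e_i^2)$ be the degree of the $i$-th point. Since $\kappa(\mu f)=2\mu$, we obtain from \eqref{form}
\[(x^2)=\lambda^2(K_Z^2)+4\lambda\mu-\sum d_ia_i^2,\qquad
\kappa(x)=\lambda (K_Z^2)+2\mu-\sum d_ia_i .\]
Eliminating $(K_Z^2)$, we arrive at the identity
\begin{equation}\label{key}
(x^2)=\lambda\kappa(x)+2\lambda\mu+\sum_{i=1}^n d_ia_i(\lambda-a_i).
\end{equation}
When $\kappa(x)\geq0$, every term on the right is non-negative. This leads to the main step of the paper.

\begin{prop}\label{reduction}
For every $\eta>0$ there is a number $R$ with the following property. If $x\in\cC$ satisfies $(x,\xi)\geq\eta$ for all $\xi\in\Xi$, then $d(x,G.o)\leq R$.
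\end{prop}
\begin{proof}
The points of $\cC$ which are ample on some model and satisfy $\kappa>0$ are dense. Indeed, to a nef class with $\kappa\geq0$ we can add a small multiple of $h$ and then a much smaller ample class. By the first inequality of \eqref{horo} we may therefore assume, after halving $\eta$, that $x$ is such a point. We write it in the form \eqref{form}. Below, all bounds depend only on $S$, $h$ and $\eta$.

First we bound $\lambda$ from below. Note that $(K_Z^2)\leq9$. In case (b), $f$ is a positive integral multiple of an element of $\Xi$, and so $2\lambda=(x,f)\geq\eta$. In case (c) we have $1=(x^2)\leq 9\lambda^2$. By \eqref{key}, it follows that
\[\mu/\lambda\leq 1/(2\lambda^2)\leq N\]
for a fixed integer $N$. The integral class
\[A=-K_Z+Nf=\lambda^{-1}(-\lambda K_Z+\mu f)+(N-\mu/\lambda)f\]
is the sum of an ample class and a nef class on $Z$, hence it is ample. From $(A^2)>0$ we get $-4N<(K_Z^2)\leq 9$, and so $(A^2)$ and $(K_Z,A)$ are bounded too. By Lemma \ref{finite} (2) there are only finitely many possibilities for $(Z,A)$ modulo $G$, and hence also for $(Z,f)$. In particular the point $A/\sqrt{(A^2)}$ of $\HH$ is at bounded distance from $G.o$. Since $(A^2)\geq1$ and
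\[(x,A)\leq 9\lambda+2N\lambda+2\mu\leq(9+4N)\lambda,\]
it remains to bound $\lambda$ from above.

Assume that $\lambda\geq2$ and put $t_i=a_i/\lambda\in(0,1]$. We divide \eqref{key} by $\lambda^2$ and use the inequality $\min(t,1-t)\leq2t(1-t)$. This gives
\begin{equation}\label{small}
\frac{\kappa(x)}{\lambda}+\frac{2\mu}{\lambda}+\sum_{i\leq r}d_i(1-t_i)+\sum_{i>r}d_it_i\leq\frac{2}{\lambda^2},
\end{equation}
where $r\geq 0$ is the number of indices $i$ with $t_i>1/2$. Let us look at the intermediate model $W=Y_r$. The push-forward $w$ of $x$ to $W$ satisfies
\begin{equation}\label{w}
\frac{w}{\lambda}=-K_W+\frac{\mu}{\lambda}f+\sum_{i\leq r}(1-t_i)e_i,\qquad
\frac{x}{\lambda}=\frac{w}{\lambda}-\sum_{i>r}t_ie_i .
\end{equation}
Applying $\kappa$, we find
\[(K_W^2)=\frac{\kappa(x)}{\lambda}-\frac{2\mu}{\lambda}-\sum_{i\leq r}d_i(1-t_i)+\sum_{i>r}d_it_i .\]
By \eqref{small} this integer has absolute value at most $1/2$. Hence $(K_W^2)=0$.

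It follows that $\sum_{i\leq r}d_i=(K_Z^2)\leq9$. As $k$ is finite, there are only finitely many possibilities modulo $G$ for the tower $W=Y_r\to\dots\to Z$ together with $f$. For each of them the nef cone of $W$ is closed. By \eqref{small} and \eqref{w}, the ample class $w/\lambda$ differs from $-K_W$ by a combination of $f,e_1,\dots,e_r$ with coefficients between $0$ and $2/\lambda^2$. Therefore there is a constant $\Lambda\geq 2$ such that $-K_W$ is nef whenever $\lambda>\Lambda$. In that case Lemma \ref{halphen} and the assumption on $x$ give
\[\eta\leq(x,-K_W)=\kappa(w)=\lambda\Bigl(\frac{2\mu}{\lambda}+\sum_{i\leq r}d_i(1-t_i)\Bigr)\leq\frac{2}{\lambda}.\]
Thus $\lambda\leq\max(\Lambda,2/\eta)$ in all cases.
\end{proof}

\section{Proof of the Theorems}\label{proofs}

We put $\varepsilon=1/(2\sqrt{(h^2)})$, and attach to each $\xi\in\Xi$ the horoball and the horosphere
\[B_\xi=\{x\in\cC\mid (x,\xi)<\varepsilon\},\qquad \Sigma_\xi=\{x\in\cC\mid (x,\xi)=\varepsilon\}.\]
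Since $2\varepsilon^2<1$, the sets $B_\xi\cup\Sigma_\xi$ are pairwise disjoint by \eqref{horo} and \eqref{meet}. They do not meet the orbit $G.o$, because $(gh,\xi)$ is a positive integer. Proposition \ref{reduction} provides a number $R$ such that the set
\[T=\cC\setminus\bigcup_{\xi\in\Xi}B_\xi\]
lies within distance $R$ of $G.o$. This set contains every $\Sigma_\xi$.

The geodesic ray from a point $go$ to $\xi\in\Xi$ consists of combinations $\alpha\, go+\beta\xi$ with $\alpha>0$ and $\beta\geq0$. These are nef and have positive anticanonical degree. Hence the ray stays in $\cC$ and crosses $\Sigma_\xi$.

\begin{thm}\label{pencils}
The group $G$ has finitely many orbits on $\Xi$.
\end{thm}
\begin{proof}
By Proposition \ref{compact}, the set
\[\Xi_0=\{\xi\in\Xi\mid (o,\xi)\leq\varepsilon e^R\}\]
is finite. Given $\xi\in\Xi$, choose $x\in\Sigma_\xi$ and $g\in G$ with $d(gx,o)\leq R$. Then $g\xi\in\Xi_0$ by \eqref{horo}.
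\end{proof}

A pencil of genus one may have finite stabilizer, and then it should not be counted as a cusp. To discard such pencils we pass to the closed convex hull $X\subset\cC$ of the orbit $G.o$. By Corollary \ref{proper}, it is a proper $\mathrm{CAT}(-1)$ space with a properly discontinuous action of $G$.

\begin{lem}\label{false}
If $G_\xi$ is finite, then $X\cap B_\xi$ is bounded.
\end{lem}
\begin{proof}
Only finitely many $g\in G$ satisfy $g\xi\in\Xi_0$. By the preceding proof, each point of $\Sigma_\xi$ is within distance $R$ of $g^{-1}o$ for one of them. Hence there is a constant $c$ with $(z,o)\leq c$ for all $z\in\Sigma_\xi$.

Let $x\in G.o$, and let $z=\alpha x+\beta\xi$ be the point where the ray from $x$ to $\xi$ crosses $\Sigma_\xi$. Then $\alpha(x,o)\leq(z,o)\leq c$ and $\alpha(x,\xi)=\varepsilon$, so that
\[\varepsilon\,(x,o)\leq c\,(x,\xi).\]
This inequality is linear in $x$, and thus it holds on the whole of $X$. On $X\cap B_\xi$ it gives $(x,o)\leq c$.
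\end{proof}

Let us recall Gromov's definition in the form (RH-3) of \cite[Section 3]{Hr}. Suppose that a countable group acts properly discontinuously on a proper Gromov hyperbolic space. An infinite subgroup without loxodromic elements is called \emph{parabolic}. It fixes a unique point at infinity, called a \emph{parabolic point}. The action is \emph{cusp uniform} if there is an invariant family of disjoint open horoballs, centered at the parabolic points, such that the action on the complement of their union is cocompact. The group is then said to be \emph{hyperbolic relative to} a finite system of representatives of the conjugacy classes of stabilizers of parabolic points.

\begin{thm}\label{main}
The action of $G$ on $X$ is cusp uniform. Its parabolic points are the elements of $\Xi_\infty=\{\xi\in\Xi\mid G_\xi\text{ is infinite}\}$.
\end{thm}
\begin{proof}
Put $T'=X\setminus\bigcup_{\xi\in\Xi_\infty}B_\xi$. This closed set is covered by $T$ and by the sets $X\cap B_\xi$ with $G_\xi$ finite. By Theorem \ref{pencils} and Lemma \ref{false}, it lies within some distance $R'$ of $G.o$. Hence $T'/G$ is compact, and we only have to determine the parabolic points.

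Let $\xi\in\Xi_\infty$ and take distinct elements $g_n\in G_\xi$. Then $(g_no,\xi)$ is constant, while $(g_no,o)\to\infty$. The vectors $u_n=g_no/(g_no,o)$ and $u=\xi/(\xi,o)$ satisfy
\[\|u_n-u\|^2=2(u_n,u)-(u_n^2)\to0.\]
Thus $\xi$ is a point at infinity of $X$, and $X\cap B_\xi$ is a horoball of $X$. A loxodromic element which fixes a point at infinity shifts the Busemann function of that point. As $G_\xi$ preserves $\log(x,\xi)$, it is parabolic.

Conversely, let $P$ be a parabolic subgroup. We represent its fixed point by an isotropic vector $\zeta\in\overline V$ with $(\zeta,o)=1$. Each $g\in P$ multiplies $\zeta$ by a positive number. This number is $1$, since otherwise $d(o,g^no)$ would grow linearly by \eqref{horo} and $g$ would be loxodromic. The ray from $o$ to $\zeta$ lies in $X$ and is given by $x_t=e^{-t}o+(\sinh t)\zeta$. For every $g\in P$ we have
\begin{equation}\label{short}
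\cosh d(x_t,gx_t)=1+e^{-2t}\bigl((o,go)-1\bigr)\to 1\qquad(t\to\infty).
\end{equation}
Suppose that $\zeta$ is not proportional to an element of $\Xi_\infty$. Then $(x_t,\xi)\to\infty$ for each $\xi\in\Xi_\infty$. Since the horoballs are open and disjoint, we have $x_t\in T'$ for arbitrarily large $t$. The number of elements of $G$ which move a given point of $T'$ by at most $1$ does not exceed the finite number
\[\#\{g\in G\mid d(o,go)\leq 2R'+1\}.\]
By \eqref{short} the group $P$ is then finite, a contradiction.
\end{proof}

Theorem \ref{A} is now proved. We turn to the dynamical degree
\[\delta(g)=\lim_{n\to\infty}(h,g^nh)^{1/n}.\]

\begin{thm}\label{conj}
For every $c$, the elements $g\in G$ with $1<\delta(g)\leq c$ form finitely many conjugacy classes.
\end{thm}
\begin{proof}
We have $\lim d(o,g^no)/n=\log\delta(g)>0$. Hence $g$ translates a geodesic line of the $\mathrm{CAT}(-1)$ space $X$ by the length $\log\delta(g)$. The function $(x,\xi)$ is unbounded on every geodesic line, so this axis is not contained in any $B_\xi$. Being connected, it meets $T$. After a conjugation it passes within distance $R$ of $o$, and then $d(o,go)\leq2R+\log c$. By Lemma \ref{finite} (1) there are finitely many such $g$.
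\end{proof}

Finally, let us say that a group \emph{satisfies FJ} if it satisfies the $K$- and $L$-theoretic Farrell--Jones conjecture with coefficients in additive categories. We refer to \cite{BFL} for the formulation, and use the following results.
\begin{enumerate}
\item[(F1)] The property FJ passes to subgroups and to directed unions. If $F$ is a finite normal subgroup of $\Gamma$ and $\Gamma/F$ satisfies FJ, then so does $\Gamma$ (see \cite{BFL}).
\item[(F2)] A group satisfies FJ if a subgroup of finite index embeds in $\GL_n(\ZZ)$, or in $\GL_n(k(t))$ with $k$ finite. Indeed, Bartels--L\"uck--Reich--R\"uping \cite{BLRR} and R\"uping \cite{Ru} prove the version with finite wreath products for these linear groups, and this version passes to subgroups and to overgroups of finite index.
\item[(F3)] Let a countable group $\Gamma$ be hyperbolic relative to $P_1,\dots,P_m$. Suppose that FJ holds for every group which has a subgroup of index at most two embedding in some $P_i$. Then $\Gamma$ satisfies FJ (Bartels \cite{Ba}).
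\end{enumerate}

\begin{thm}\label{FJ}
Let $k$ be an algebraic extension of $\FF_p$ and $S$ any surface over $k$. Then $\Bir(S)$ and all its subgroups satisfy FJ.
\end{thm}
\begin{proof}
The surface comes from a surface $S_0$ over a finite subfield $k_0$. The group $\Bir(S)$ is the directed union of the groups $\Bir(S_0\otimes k')$, where $k'$ runs over the finite extensions of $k_0$ in $k$. By (F1) we may assume that $k$ is finite, and it is enough to treat $\Bir(S)$ itself.

If $S$ is geometrically rational, the assertion follows from Theorem \ref{A}, Lemma \ref{stab}, (F2) and (F3). Otherwise, by Mori's theorem, we may assume that $K_S$ is nef or that $S$ is a conic bundle over a curve $B$ of positive genus.

When $K_S$ is nef, we have $\Bir(S)=\Aut(S)$. This group maps to $\GL_n(\ZZ)$ with finite kernel, as we noted after Lemma \ref{finite}. Thus (F1) and (F2) apply.

In the remaining case every rational curve lies in a fiber, so $\Bir(S)$ preserves the fibration. The group $\Aut(B)$ is finite since $k$ is finite. The kernel of $\Bir(S)\to\Aut(B)$ is the automorphism group of a conic over $k(B)$, and it embeds in $\GL_9(k(B))$. As $k(B)$ is a finite extension of $k(t)$, we conclude by (F2).
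\end{proof}

\end{document}
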